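# Hypergraph matchings beyond the nibble barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We improve the Gould–Kelly theorem on nearly perfect matchings in almost regular $r$-uniform hypergraphs. Its square-root bottleneck in the pair codegree is removed, and so is its condition on the top codegree. In particular, every $D$-regular linear $r$-uniform hypergraph on $n$ vertices has a matching missing at most $nD^{-1/(r-2)+o(1)}$ vertices. This improves the best known exponent for every $r\ge3$ and is optimal for $r=3$. It also follows that every Steiner triple system of order $n$ has chromatic index $n/2+n^{o(1)}$ or less.

## 1. Introduction

Fix $r\ge3$. An *$r$-graph* is an $r$-uniform hypergraph, possibly with multiple edges. Let $H$ be an $r$-graph on $n$ vertices in which every $j$ vertices lie in at most $D_j$ edges, where $D_2\ge\dots\ge D_r$. The *leftover* of a matching is the number of vertices it misses.

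### Known results

Suppose all degrees are $(1\pm\varepsilon)D$. Rödl's nibble gives leftover $o(n)$ when $\varepsilon$ and $D_2/D$ are $o(1)$ (Frankl–Rödl [3], Pippenger). For regular linear $H$ (that is, $D_2=1$), Alon, Kim and Spencer [1] obtained leftover $nD^{-1/(r-1)+o(1)}$. Kostochka and Rödl [11] and Vu [15] extended this to larger codegrees. The two strongest general bounds I know of are the following (see also the recent account in [12]).

* Kang, Kühn, Methuku and Osthus [9] obtained, for $r\ge4$ and under mild side conditions, leftover $n(D/D_2)^{-1/(r-1)-\eta}$ for any $\eta<\frac{r-3}{(r-1)(r^3-2r^2-r+4)}$.
* Gould and Kelly [6, Theorem 1.4] obtained leftover $nB_0^{-1+\gamma}\log^{O(1)}D$ for any fixed $\gamma>0$, where
$$B_0=\min\Big\{\sqrt{D/D_2},\ \min_{4\le j\le r}(D/D_j)^{1/(j-1)},\ 1/\varepsilon\Big\}.$$

Much smaller leftovers are known for special 3-graphs, such as Latin squares and Steiner triple systems [10, 14].

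### New results

**Theorem 1.** For $r\ge3$ and $\gamma,A>0$ there is $C$ such that the following holds. If all degrees of $H$ are $(1\pm\varepsilon)D$ and
$$1\le B\le\min\Big\{\min_{2\le j\le r-1}(D/D_j)^{1/(j-1)},\ 1/\varepsilon\Big\},$$
then $H$ has a matching $M$ with leftover at most $CnB^{-1+\gamma}$.

Moreover, given at most $B^A$ functions $\omega:V(H)\to\mathbb R_{\ge0}$ with $\omega(V(H))\ge B\max\omega$, we can also require $\omega(V(H)\setminus V(M))\le CB^{-1+\gamma}\omega(V(H))$ for all of them.

The choice $B=B_0$ is always allowed. The gain is that $\sqrt{D/D_2}$ becomes $D/D_2$, and the term $j=r$ disappears. The exponent $-1$ is optimal: the complete $r$-graph on $N\equiv1\pmod r$ vertices allows $B=\Theta(N)$ and has no perfect matching. Disjoint Steiner triple systems of order $1 \bmod 6$ show the same for linear 3-graphs.

Gould and Kelly allow larger, locally sparse families of weight functions, with two-sided bounds. I do not obtain that generality, or their list-colouring consequences, with the new $B$.

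Theorem 1 comes from a quantitative form of Kahn's theorem [8] on rounding fractional matchings. For $x:E(H)\to\mathbb R_{\ge0}$ write $x(S)=\sum_{e\supseteq S}x_e$.

**Theorem 2.** For $r\ge3$ and $\gamma>0$ there is $C$ such that the following holds for $0<q\le1$. If $x(S)\le q^{|S|-1}$ whenever $1\le|S|\le r-1$, then there is a random matching $M$ with
$$\mathbb P(e\in M)\ge(1-Cq^{1-\gamma})\,x_e\qquad\text{for every edge }e.$$

**Corollary 3.** If $H$ has maximum degree at most $D$ and $2\le B\le\min_{2\le j\le r-1}(D/D_j)^{1/(j-1)}$, then its chromatic index satisfies
$$\chi'(H)\le D+O_{r,\gamma}(DB^{-1+\gamma}+\log n\log B).$$

Substituting the codegrees gives the following, with $o(1)$ terms in exponents omitted. The fourth row uses the auxiliary 6-graph of [6, Section 5.2].

| Quantity | Previous bound | New bound |
|---|---|---|
| Leftover, regular linear 3-graphs | $nD^{-1/2}$ [1] | $nD^{-1}$ |
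| Leftover, regular linear $r$-graphs, $r\ge4$ | $nD^{-1/(r-1)-\eta}$ [9] | $nD^{-1/(r-2)}$ |
| Leftover, $(t,r,n)$-Steiner systems, $t\ge3$ | $n^{1-\min\{1/2,\,(t-1)/(r-1)\}}$ [6] | $n^{1-(t-1)/(r-2)}$ |
| Leftover, rainbow triangle factors | $n^{3/5}$ [6] | $n^{1/2}$ |
| $\chi'-D$, Steiner triple systems and Latin squares | $n^{2/3-1/96}$ [9] | $n^{o(1)}$ |

### Method

We first cover a constant fraction of the vertices. We then run $O(\log(1/q))$ rounds of augmentation along copies of a fixed tree. Each round reduces the number of uncovered vertices by a constant factor and moves the rest to well-spread positions.

All rounds are planned in advance as a fractional solution of one linear system. We execute the plan by a random greedy process, and after each step we repair the remaining plan so that the system stays exactly satisfied. The key fact, Lemma 7, is that the repairs are tiny in every coordinate.

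Augmenting after a nibble was used in [9, 10]. The repair is inspired by constraint-preserving random walks [2, 13] and regularity boosting [5]. The moment computation follows the pattern of [7].

## 2. Conventions and a reduction

We may assume that $\gamma<1$ and that $q$ is small. Fix an integer $m\ge6/\gamma$ and put
$$\delta=q^{1/m}.$$
Constants $C$ and implicit constants depend only on $r$ and $m$, and $C_k$ may also depend on $k$. A quantity is *negligible* if it is $O_A(q^A)$ for every $A$. We write *w.o.p.* for "except with negligible probability".

Besides Chernoff bounds, we use Freedman's inequality [4]. It says that a martingale with increments at most $b$ in absolute value and total conditional variance at most $v$ ever deviates by $a$ with probability at most $2\exp(-a^2/(2v+2ab))$.

Merge parallel edges. Let the $x'_e/q^{r+1}$ be independent Poisson variables with means $(1-2q)x_e/q^{r+1}$. Reset $x'_e$ to $0$ if $e$ contains a vertex with $x'(v)>1-q$, or a set $S$ with $2\le|S|\le r-1$ and $x'(S)>2q^{|S|-1}$.

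By Chernoff, resetting $e$ has negligible probability, even after size-biasing $x'_e$ (which adds $q^{r+1}$ to it). Hence $\mathbb Ex'_e\ge(1-3q)x_e$. Chernoff and Markov also give, for each $v$,
$$x'(v)\ge x(v)-4q\quad\text{w.o.p.}\tag{1}$$

Take $\lceil r/q\rceil$ disjoint copies of this weighted hypergraph. On the copies of each $v$, add a uniformly weighted complete $r$-graph of *padding edges* that raises their weighted degree to $1$. The result satisfies the hypothesis of Theorem 2 with $2q$ in place of $q$. By restricting matchings to the first copy, it suffices to prove Theorem 2 when
$$x(v)=1\ \text{ for all }v,\qquad x_e\ge q^{C}\ \text{ for all }e.$$
We assume this from now on.

## 3. An augmenting tree

Give each ordering $\vec e$ of an edge $e$ the weight $\mu(\vec e)=x_e/(r-1)!$, and all other $r$-tuples weight $0$. For $j\le r-1$, the tuples with $j$ prescribed coordinates have total weight at most $q^{j-1}$, with equality when $j=1$.

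A *tree* is an $r$-graph built from one edge by repeatedly adding an edge that meets the earlier ones in exactly one vertex. Our trees have ordered edges and maximum degree at most 2. A *leaf* is a vertex of degree 1. A map $\varphi$ from a tree to $V(H)$ has weight $\mu(\varphi)=\prod_e\mu(\varphi(e))$.

The maps with a prescribed image for one vertex have total weight $1$. Those sending a given edge to $\vec e$ have total weight $\mu(\vec e)$. In both cases, exposing the edges one at a time shows that non-injective maps carry an $O(q)$ fraction of the weight.

**Lemma 4.** Prescribe the images of $k\ge1$ leaves of a tree. The maps obeying this have total weight at most $q^{k-1}$ if some leaf is not prescribed, and at most $q^{k-2}$ otherwise.

*Proof.* Root the tree at a prescribed leaf. For a vertex $u$, let $G_u(v)$ be the weight of the admissible maps of the subtree below $u$ that send $u$ to $v$. Let $k_u$ be the number of prescribed non-root leaves in this subtree. Call $u$ *full* if all its non-root leaves are prescribed.

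We claim that $\sum_vG_u(v)\le q^{k_u-1}$ if $u$ is full, and $\max_vG_u(v)\le q^{k_u}$ otherwise. This is clear for non-root leaves. Suppose $j$ of the $r-1$ children of $u$ are full.

* If $j\le r-2$, fixing the images of $u$ and of these children leaves edge weight at most $q^j$. So $G_u(v)\le q^jq^{k_u-j}$.
* If $j=r-1$, fixing the children and summing over $v$ gives $\sum_vG_u(v)\le q^{r-2}q^{k_u-(r-1)}$.

At the root $k_u=k-1$, which proves the lemma. ∎

Take two complete $(r-1)$-ary rooted graph trees of depth $m$, and join one depth-$m$ node of the first to one of the second. Replace the nodes by disjoint $r$-sets, the *old edges*. Then add pairwise disjoint *new edges*:

* for each pair of adjacent nodes, an edge with one vertex from each and $r-2$ fresh vertices;
* for each of the two roots, a *terminal* edge with one vertex from the root and $r-1$ fresh vertices.

Call the resulting tree $\mathsf T$. It has $g$ old edges and $g+1$ new edges, for some $g$. The fresh vertices are *slots*, numbered $1,\dots,h$. The $h-r$ vertices in no new edge are *exits*. An old edge contains an exit exactly when it has depth $m$. Exchanging the old edges for the new ones covers the slots and uncovers the exits.

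**Lemma 5.** Let $J$ be a set of slots and $F$ a set of old edges, with $|J|+|F|\ge2$. Prescribe $\varphi$ on $J\cup\bigcup F$, and let $\Lambda=\sum_\varphi\prod_{e\notin F}\mu(\varphi(e))$. Let $\iota=1$ if some member of $F$ contains an exit, and $\iota=0$ otherwise. If $p\le1$ and $q/p=O(\delta^3)$, then
$$p^{2-\iota-|J|}\Lambda\le Cq.$$

*Proof.* Delete the edges of $F$ and then the isolated vertices. Let the $i$th component contain $t_i$ vertices of $\bigcup F$. The components and the members of $F$ form an incidence tree, so $\sum_i(t_i-1)=|F|-1$.

Call a component *saturated* if all its leaves are prescribed. Put $s_i=1$ in this case and $s_i=0$ otherwise. Lemma 4 gives $\Lambda\le q^\beta$, where
$$\beta=|J|+\sum_i(t_i-1-s_i).$$
If $F=\emptyset$, then $\beta=|J|-1$ and we are done. So assume $F\ne\emptyset$.

A component with $t_i=1$ that contains an old edge contains a leaf node of the graph tree, and hence an exit. So negative summands come only from saturated components consisting of one terminal edge. Let their number be $z\le2$. Then $|J|\ge2z$ and $\beta\ge|J|-z$.

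*Case $|J|\le1$.* Here $\beta\ge1$, which suffices. Indeed $z=0$, and if $J=\emptyset$ then no component is saturated, so $\beta=|F|-1$.

*Case $|J|\ge m$.* The left side is at most $(q/p)^mq^{-2}\le Cq$.

*Case $2\le|J|<m$.* Mark the $z$ roots at those terminal edges. If $\iota=1$, also mark one member of $F$ containing an exit. The path between two marked edges has at least $m$ new edges, so it meets an unsaturated component. Removing the unsaturated components from the incidence tree therefore leaves at least $z+\iota$ pieces. Hence $\sum_{s_i=0}(t_i-1)\ge z+\iota-1$, and so $\beta\ge|J|+\iota-1$. The left side is at most $q(q/p)^{|J|+\iota-2}\le q$. ∎

## 4. The plan

Put $\alpha=1-r/h$, and let $T$ be least with $\alpha^T\le q/\delta^3$. For a number $p_1=\Theta(1)$ fixed below, set
$$p_t=p_1\alpha^{t-1},\qquad p_*=p_{T+1}=\Theta(q/\delta^3),\qquad\theta=p_1/T.$$

**Tokens.** Each token $c$ has a mass $\mu_c$, a *footprint* in $V(H)$, and a set of *parents*.

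* Each vertex $v$ is a token, with mass $1$, footprint $\{v\}$ and no parents. It is *located* at $v$.
* A *block* is $b=(t,i,f,\vec e)$, with *level* $t\in[T]$, *type* $i\in[h]$, an old edge $f$ of $\mathsf T$, and an ordered edge $\vec e$ of $H$. Its mass is $\mu(\vec e)$, its footprint is $e$, and its parents are the vertices of $e$.
* If $t<T$, this block has a *port* $(b,z)$ for each exit $z\in f$. The port is located at the vertex of $\vec e$ corresponding to $z$. It has the level, type, mass and footprint of $b$, and its only parent is $b$.

Vertices and ports are called *holes*. Blocks stand for matching edges that may later be exchanged, and holes stand for uncovered vertices. Let $d_b$ be the number of ports of $b$; it does not depend on $\vec e$.

**Reactions.** A reaction $Q$ *consumes* its inputs $\mathrm{In}(Q)$, *produces* its outputs $\mathrm{Out}(Q)$, and has a nominal weight $\bar y_Q$.

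* The *placement* of a block $b$ of level $t$ consumes its parents and produces $b$. Its weight is $(p_t+\theta+d_bp_*)\mu_b$.
* A *move* of level $t$ and type $i$ is given by a map $\varphi$ on $\mathsf T$ with $\mu(\varphi)>0$ and holes $c_1,\dots,c_h$, with $c_j$ located at $\varphi(j)$. If $t=1$, then $c_j$ is a vertex. Otherwise $c_j$ is a port of level $t-1$ and type $j$. The move consumes the $c_j$ and the $g$ blocks $(t,i,f,\varphi(f))$, and produces all ports of these blocks. Its weight is $p_1\mu(\varphi)$ if $t=1$, and $p_t\mu(\varphi)\prod_j\frac{\mu_{c_j}}{h-r}$ otherwise.
* The *sink* of a token $c$ consumes $c$ and produces nothing. Its weight is $\theta\mu_c$ for a block and $p_*\mu_c$ for a hole.
* The *source* of a port $c$ consumes its block and produces $c$. Its weight is $p_*\mu_c$.

Every producer of a token consumes all its parents. The *shape* of a move consists of its level, its type and, if $t\ge2$, the exits defining $c_1,\dots,c_h$. Each level has $O(1)$ shapes.

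Moves consume a block of level $t$ with total weight $p_t\mu_b$. They produce a port of level $t$ with total weight $p_t\mu_c$ and consume it with total weight $hp_{t+1}\mu_c/(h-r)=p_t\mu_c$. So production equals consumption at every block and port. Choose $p_1$ so that every vertex is consumed with total weight $1$:
$$r\sum_{(t,i,f)}(p_t+\theta+d_bp_*)+h^2p_1+p_*=1.\tag{2}$$
The left side is $p_1$ times a quantity of order $1$, so $p_1=\Theta(1)$.

A move is *degenerate* if the footprints of its $g+h$ inputs are not pairwise disjoint. Apply the remark before Lemma 4 to $\mathsf T$, with a pendant edge added at each slot if $t\ge2$. It shows that degenerate moves carry an $O(q)$ fraction of the move weight at each token.

Discard the degenerate moves. To restore the balance, add the weight of each one to the sinks of its inputs. For each of its outputs, also transfer that weight from the sink of the block to the source of the port. The resulting *initial weights* are $(1+O(\delta^3))\bar y_Q$ for sinks and sources, and $\bar y_Q$ otherwise. From now on all moves are nondegenerate.

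**Schedule.** Time $s$ runs through stages $0,\dots,T$. Placements are *active* in stage $0$, which has length $\log^2(1/q)$. Moves of level $t$ are active in stage $t$, which has length $\log(p_t/p_*)$. Sinks and sources are never active. The total time is $O(\log^2(1/q))$.

Let $\bar y_Q(s)=\bar y_Qe^{-s'}$, where $s'$ is the time for which $Q$ has been active by time $s$. Define $p_t(s)\in[p_*,p_t]$ likewise. Set
$$\bar\ell_c=\bar\ell_c(s)=\begin{cases}h^2p_1(s)&c\text{ a vertex},\\ p_{t+1}(s)\mu_c/\alpha&c\text{ a port of level }t,\\ \theta\mu_c&c\text{ a block}.\end{cases}$$

**Lemma 6.** Fix a time $s$, a level $t$, and a set $I$ of at most $k$ tokens. Consider the sum of $\bar y_Q(s)\prod_{c\in\mathrm{In}(Q)\cap I}\bar\ell_c^{-1}$ over moves of level $t$. It is at most

1. $C_k\theta^{-g}$, over moves with at least one input in $I$;
2. $C_k\theta^{-g}q/p_t(s)$, over moves with at least two inputs in $I$;
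3. $C_k\theta^{-g}q$, over moves with at least two inputs in $I$, one of which is a block with ports.

*Proof.* Split the sum according to the type, the slots $J$ and old edges $F$ whose tokens lie in $I$, and those tokens. There are $O_k(1)$ cases. The masses in the $\bar\ell_c$ cancel the corresponding factors of $\bar y_Q$, and the sum over each remaining port contributes $1$. So each case contributes at most $Cp^{1-|J|}\theta^{-|F|}\Lambda$, where $p=p_t(s)$. If $|J|+|F|=1$, then $\Lambda=1$. Otherwise apply Lemma 5. ∎

## 5. States and the repair lemma

A *state* consists of a time, a set of remaining reactions with weights $y_Q>0$, and a number $\xi_c\ge0$ and a status for each token. The status is *pending*, *present*, *dead* or *frozen*, and $\xi_c=0$ exactly for dead tokens. Pending and present tokens are *live*. Put
$$w_Q=\bar y_Q(s)\prod_{c\in\mathrm{In}(Q)}\xi_c,\qquad\ell_c=\sum_{Q:\,c\in\mathrm{In}(Q)}y_Q,$$
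and let $Y_c$ be the part of $\ell_c$ due to moves. A state is *good* if the following hold.

* **(S1)** A present token has $\ell_c=1$ and no remaining producer. A pending token has live parents, and its producers have total weight $\ell_c$.
* **(S2)** No remaining reaction involves a dead token or belongs to an earlier stage. Sinks of live tokens and sources of pending ports remain. Live inputs of active reactions are present.
* **(S3)** $\xi_c\bar\ell_c\le3$ for every token, and $\xi_v\ge1$ for every live vertex.
* **(G1)** $y_Q/w_Q\in[\frac12,2]$ for every remaining reaction.
* **(G2)** $Y_c/(\xi_c\bar\ell_c)\in[\frac12,2]$ for every live hole.
* **(G3)** For distinct live $a,c$, the sum of $w_Q$ over remaining moves consuming both is at most $\delta^2\xi_a\bar\ell_a\,\xi_c\mu_cp_*$. Here $p_*$ is replaced by $\theta$ if $c$ is a block without ports.

Fix a good state for the rest of this section. The conditions give $\xi_c\bar\ell_c\le2\ell_c\le2$ for live tokens, and $\ell_c\le CY_c$ for live holes. In stage $0$, the placement of $b$ has weight at most $Ce^{-s}\mu_b$.

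For live $c$, let $\sigma_c\le2\ell_c$ be the weight of its sink plus that of its source, if one remains. For distinct live $a,c$, let $y(a,c)$ be the weight of the reactions that consume $a$ and involve $c$. We set $y(a,c)=0$ if $a=c$ or $a$ is a parent of $c$. No reaction consumes both a token and its parent. We have
$$y(a,c)\le C\delta^2\ell_a\sigma_c.\tag{3}$$
For moves consuming $c$, this follows from (G1) and (G3). For moves producing $c$, apply (G3) to $a$ and the block of $c$, and compare with the source of $c$. Placements contribute only when $a,c$ are vertices, and then at most $Cq\le\delta^2p_*$.

**Multipliers.** For an active reaction $P$, define $\lambda_c=\lambda_c^P$ by
$$\lambda_c=\begin{cases}0&c\text{ a live input of }P,\\ 1/\ell_c&c\text{ a live output of }P,\\ \prod_{a\text{ parent of }c}\lambda_a&c\text{ any other pending token},\\ 1&\text{otherwise}.\end{cases}$$
Put $\lambda_Q^P=\prod_{c\in\mathrm{In}(Q)}\lambda^P_c$. Every nonzero multiplier is at least $1$. We say that $P$ *kills* $c$ if $\lambda_c=0$, and that it *boosts* its live outputs and their pending children. Every reaction involving a killed token has $\lambda_Q=0$.

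A placement boosts at most one block and its ports, and affects only tokens whose footprints meet it. A move kills only its inputs, and boosts only ports of its own level and type, at most one for each exit. The inputs of a move have disjoint footprints, and the ports among them have distinct types and a lower level than its blocks. These facts give:

* **(P1)** If $P$ boosts an input of $Q$, then all other inputs of $Q$ have multiplier $1$.
* **(P2)** Among all the inputs of moves of one shape, $P$ boosts at most one. This stays true if some of these ports are replaced by their blocks.

By (P1), for every $I\subseteq\mathrm{In}(Q)$,
$$\Big|\lambda_Q-\prod_{a\in I}\lambda_a\Big|\le\sum_{a\in\mathrm{In}(Q)\setminus I}|\lambda_a-1|.\tag{4}$$

For $a\ne c$, let $\kappa(a,c)$ be the weight of the active reactions killing both. Then
$$\kappa(a,c)\le\begin{cases}Ce^{-s}&\text{in stage }0,\\ Cq&\text{in stage }0\text{, if the footprints are disjoint},\\ C\delta^2&\text{in later stages, by (3)}.\end{cases}\tag{5}$$

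For a function $u$ on remaining reactions and a live token $c$, let
$$(\partial u)(c)=\frac1{\ell_c}\Big(\sum_{Q:\,c\in\mathrm{In}(Q)}y_Qu(Q)-\sum_{Q:\,c\in\mathrm{Out}(Q)}y_Qu(Q)\Big).$$
Put $\Gamma(Q,P)=\lambda^P_Q-1+\mathbf 1_{Q=P}/y_P$. Sums over $P$ always run over remaining active reactions.

**Lemma 7 (repair).** There are numbers $U(Q,P)$, vanishing whenever $\lambda_Q^P=0$, such that $\partial\big(\Gamma(\cdot,P)+U(\cdot,P)\big)=0$ for every $P$, and for every $Q$
$$\max_P|U(Q,P)|\le C\delta^2,\qquad\sum_Py_PU(Q,P)^2\le C\delta^2.\tag{6}$$

*Proof.* Give reactions the measure $y$ and live tokens the measure $\ell$. Kernels act and compose by integration against these measures, and $\|\cdot\|$ is the $L^2$ norm. Write $\|\phi\|_\sigma^2=\sum_c\sigma_c\phi(c)^2\le2\|\phi\|^2$.

Let $\|A\|_\diamond$ be the largest row or column integral of $|A|$. This norm is submultiplicative. It bounds the operator norms of $A$ and $A^*$ on $L^\infty$ and, by Schur's test, on $L^2$.

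Call $A$ *tame* if $\|A\|_\diamond\le C$. Call a tame kernel with rows indexed by live tokens *diffuse* if $|A(c,\cdot)|\le C\delta^2\sigma_c/\ell_c$. A diffuse kernel multiplied on the right by a tame one is diffuse. For diffuse $A$, Cauchy–Schwarz gives
$$\|A^*\phi\|_\infty\le C\delta\|\phi\|_\sigma,\qquad\|Au\|_\infty\le C\delta\|u\|.\tag{7}$$

*Step 1: an approximate inverse.* The operator $\partial$ is tame. By (3), $K(c,a)=y(a,c)/(\ell_a\ell_c)$ is diffuse.

Let $(R_0\phi)(Q)$ be the sum of $\phi$ over the live inputs of $Q$. Let $(N\phi)(c)$ be the sum of $\phi$ over the parents of $c$ if $c$ is pending, and $0$ otherwise. Both are tame; for $N$, note that $\sum\ell_c\le r\ell_a$ over the pending children $c$ of $a$. Also $N^3=0$.

By (S1), $\partial R_0=\mathrm{Id}-N+W_0$ with $|W_0|\le K$. Put $N'=\mathrm{Id}+N+N^2$, $R=R_0N'$ and $W=W_0N'$. Then $R$ is tame, $W$ is diffuse, and
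$$\partial R=\mathrm{Id}+W.$$

The kernel $L(c,P)=|\lambda_c^P-1|$ is at most $N'|\partial|$ entrywise, so it is tame. By (4), $\Gamma$ is tame too.

By (S1), $\ell_c(\partial\Gamma)(c,P)$ is the consumption minus the production of $c$ under the weights $y_Q\lambda_Q$, less $1$ if $c$ is present and not killed or is an output of $P$. This expression becomes zero if we replace $\lambda_Q$ by $\lambda_c$ for consumers, and by the product of the parents' multipliers for producers. So (4) gives $|\partial\Gamma|\le KL$, and $\partial\Gamma$ is diffuse. Moreover, $(\partial\Gamma)(c,P)=0$ if $P$ kills $c$.

*Step 2: an exact solution.* For a kernel $G(Q,P)$, let $[G]$ be the least $a$ with $\|G\|_\diamond\le a$ and $|\partial G(c,P)|\le a\delta^2\sigma_c/\ell_c$ for all $c,P$. We construct $\mathcal SG$ with
$$\partial\,\mathcal SG=-\partial G,\qquad|\mathcal SG|\le C\delta^2[G],\qquad\|\mathcal SG(Q,\cdot)\|\le C\delta[G].\tag{8}$$
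By scaling, assume $[G]=1$. For functions $\zeta$ on live tokens and $\nu$ on reactions, define
$$\mathcal A(\zeta,\nu)=(\mathrm{Id}+W)\zeta-W\partial\nu=\partial\big(R(\zeta-\partial\nu)+\nu\big).$$

A vector $(\zeta,\nu)=\mathcal A^*\phi$ has $\zeta=\phi+\psi$ and $\nu=-\partial^*\psi$, where $\psi=W^*\phi$. At the sink of $c$, $\partial^*\psi$ equals $\psi(c)$. At the source of a live port $c$ of $b$ it equals $\psi(b)-\psi(c)$, and this source weighs at most four times the sink of $b$. Hence $\|\psi\|_\sigma\le C\|\nu\|$, and so
$$\|\phi\|_\sigma\le C\|(\zeta,\nu)\|.\tag{9}$$
By (7), $\|\nu\|_\infty\le C\delta\|(\zeta,\nu)\|$. Using (7) again, the linear map $\Phi(\zeta,\nu)=\nu-R\partial\nu-RW(\zeta-\partial\nu)$ satisfies
$$\|\Phi(\zeta,\nu)\|_\infty\le C\delta\|(\zeta,\nu)\|\quad\text{on the range of }\mathcal A^*.\tag{10}$$

Let $\Pi$ be the orthogonal projection onto that range. For $u=G(\cdot,P)$, take $(\zeta,\nu)=\Pi(\partial u,u)=\mathcal A^*\phi$. Then $\mathcal A(\zeta,\nu)=\mathcal A(\partial u,u)=\partial u$. Define
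$$-\mathcal SG(\cdot,P)=R(\zeta-\partial\nu)+\nu=R\partial u+\Phi(\zeta,\nu).$$
This gives the identity in (8). The kernel $R\partial G$ is tame with entries $O(\delta^2)$, so it obeys both bounds in (8).

For the $\Phi$ term, (7) and (9) give
$$\|(\zeta,\nu)\|^2=\langle\phi,\partial u\rangle\le C\delta\|(\zeta,\nu)\|.$$
So its entries are $O(\delta^2)$ by (10). Finally, this term is the kernel of the operator $\Phi\Pi(\partial G,G)$, which has norm $O(\delta)$ from $L^2$ to $L^\infty$. Each of its rows therefore has $L^2$ norm $O(\delta)$. This proves (8).

*Step 3: avoiding reactions that die.* Let $\chi(Q,P)=\mathbf 1[\lambda_Q^P=0]$, which is tame by (4). Put $G_0=\Gamma$ and, with $\chi U_i$ denoting the entrywise product,
$$U_i=\mathcal SG_i,\qquad E_i=\mathbf 1_{c\in\mathrm{Out}(P)}\,\partial(\chi U_i),\qquad G_{i+1}=-\chi U_i+RE_i.$$
The kernels $\chi U_i$, $E_i$ and $RE_i$ have entries and $\diamond$-norms at most $C\delta^2[G_i]$.

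The function $RE_i(\cdot,P)$ is supported on reactions with a boosted input. By (P1) it vanishes where $\chi=1$, and hence so does $U_i+G_{i+1}$. If $P$ kills $c$, it follows by induction that
$$\partial G_{i+1}(c,P)=-\partial(\chi U_i)(c,P)=\partial G_i(c,P)=0.$$

If $c$ is neither killed nor produced by $P$, then (4) gives $|\partial(\chi U_i)(c,P)|\le C\delta^2[G_i]\,(KL)(c,P)$. Since
$$\partial G_{i+1}=-\mathbf 1_{c\notin\mathrm{Out}(P)}\,\partial(\chi U_i)+WE_i,$$
we get $[G_{i+1}]\le C\delta^2[G_i]$. So $U=\sum_{i\ge0}(U_i+G_{i+1})$ converges, satisfies (6), and vanishes where $\chi=1$. By telescoping, $\partial U=-\partial\Gamma$. ∎

## 6. The process

Start with the initial weights, all $\xi_c=1$, the vertices present, all other tokens pending, and $M=\emptyset$. Divide each stage into steps of a very small length $\tau$. In a step from a good state, at most one active reaction *fires*, and $P$ does so with probability $\tau y_P$.

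* **If $P$ fires,** multiply each $\xi_c$ by $\lambda_c^P$ and each $y_Q$ by $\lambda_Q^P+U(Q,P)$. Killed tokens become dead, live outputs become present, and reactions of weight $0$ are deleted. If $P$ is a move whose inputs were all live, add the images of its new edges to $M$.
* **If nothing fires,** multiply each $\xi_c$ by $1-\tau\sum_Py_P(\lambda_c^P-1)$, and each $y_Q$ by $1-\tau\sum_Py_P(\Gamma+U)(Q,P)$.

Whenever an instance of (G1), (G2) or (G3) fails, freeze the live inputs of $Q$, the token $c$, or the tokens $a,c$, respectively. Freeze their pending descendants too. Tokens frozen in this way are *spoiled*. A reaction with no live input involves no live token, and is always deleted at once.

At the end of each stage, after any spoiling, do the following.

* **Stage 0.** Delete the placements, adding the weight of each to the sinks of its live inputs. Freeze the pending blocks and their live ports. We say these tokens *expire*.
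* **Stage $t\ge1$.** Add the edges of the present blocks of level $t$ to $M$. Freeze these blocks, and the live holes available to level $t$ (vertices if $t=1$, ports of level $t-1$ otherwise). Freeze the pending ports of level $t$; these ports *expire*.

**The process is well defined.** Lemma 7 preserves (S1) exactly in both kinds of step, and freezing only removes constraints. Condition (S2) holds by construction. Condition (S3) follows from $\xi_c\bar\ell_c\le2\ell_c$, $\lambda_c\le1/\ell_c$ and $\lambda_v\le1$, since frozen $\xi_c$ are constant and $\bar\ell_c$ never increases. Thus every step starts from a good state.

**$M$ is a matching.** The edges of $M$, the edges of present blocks and the locations of present holes stay pairwise disjoint. Indeed, a firing only redistributes vertices of the present tokens it kills.

**Discretisation.** Each firing kills a token, so the number of firings is bounded independently of $\tau$. So are all weights, all multipliers and the reciprocals of the nonzero ones. Errors of $O(\tau^2)$ per step or $O(\tau)$ per firing therefore sum to $O_{H,q}(\tau)$. We choose $\tau$ so small that these errors are negligible, and omit them. The *drift* of a quantity is its conditional expected increment divided by $\tau$.

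**Lemma 8.** Let $I$ be a set of at most $k$ inputs of moves of one shape and level $t$, and let $I'\subseteq I$. At any stopping time,
$$\mathbb E\Big[\mathbf 1\{\text{all of }I'\text{ have expired}\}\prod_{c\in I}\xi_c\Big]\le C_k(p_*/p_t)^{|I'|}.$$

*Proof.* First let $I'=\emptyset$. The drift of $\prod_I\xi_c$ is this product times
$$\sum_Py_P\Big(\prod_I\lambda_c-1-\sum_I(\lambda_c-1)\Big).$$
By (P2), the bracket is at most the number of pairs in $I$ killed by $P$. By (5), the sum is at most $C_k(e^{-s}+\delta^2)$, whose integral over the whole process is $O_k(1)$. Optional stopping gives the claim. The same argument applies if some ports are replaced by their blocks.

A block expiring after stage $0$ has $\theta\mu_b\xi_b\le2\ell_b\le C\mu_be^{-\log^2(1/q)}$. So $\xi_b$ is negligible, and its live ports have the same value of $\xi$.

Now let $c$ be a port of $b$ that expires after stage $t-1\ge1$. The ratio $z=\xi_c/\xi_b$ equals $1$ at the start of that stage. While $c$ is pending, $z$ changes only when nothing fires. Let $y'$ be the weight of the source of $c$. The active consumers of $b$ weigh $\ell_c-y'$, so $z$ changes at rate
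$$-z(1-y'/\ell_c)\le-z+4p_*/p_{t-1},$$
by (G1) and (G2). Hence $\xi_c\le C(p_*/p_t)\xi_b$ from expiry onwards. Substituting these bounds for the members of $I'$ reduces the lemma to the first case. ∎

**Lemma 9.** Each token is spoiled with negligible probability.

*Proof.* Each token is involved in at most $q^{-C}$ reactions, so only $q^{-C}$ instances of (G1)–(G3) can spoil it. It suffices to treat one instance.

*(G1).* Follow $\rho=y_Q/w_Q$ until $Q$ is deleted. It starts at $1+O(\delta^3)$. A firing with $\lambda_Q\ne0$ multiplies it by $1+U(Q,P)/\lambda_Q$. A step without firing multiplies it by
$$1-\tau\sum_Py_P\Big(U(Q,P)+\lambda_Q-1-\sum_{c\in\mathrm{In}(Q)}(\lambda_c-1)\Big).$$
By (P1), its drift has absolute value at most
$$2\sum_Py_P|U(Q,P)|\,|\lambda_Q-1|+2\sum_{a\ne c\in\mathrm{In}(Q)}\kappa(a,c)\le C\delta^2.$$
Here we used (5), (6) and the tameness of $L$. By (6), its increments and its variance per unit time are also $O(\delta^2)$. The transfer to sinks after stage $0$ changes $\rho$ negligibly. Freedman's inequality keeps $\rho$ in $[\frac12,2]$ w.o.p.

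*(G2).* Summing over the moves that consume $c$, put
$$U_c(P)=Y_c^{-1}\sum_Qy_Q\big(\lambda_Q-\lambda_c+U(Q,P)\big).$$
This vanishes if $\lambda_c=0$. By (4) and $\ell_c\le CY_c$, it differs from an average of the $U(Q,P)$ by at most $C(KL)(c,P)$. So it satisfies (6).

The ratio $Y_c/(\xi_c\bar\ell_c)$ starts at $1-O(q)$. A firing that does not kill $c$ multiplies it by $1+U_c(P)/\lambda_c$. A step without firing multiplies it by $1-\tau\sum_Py_PU_c(P)$. The argument for (G1) applies.

*(G3).* Fix $a,c$, a shape, and a time interval of length at most $1$. On this interval, nominal quantities vary by bounded factors. Summing over the moves of this shape that consume $a$ and $c$, put
$$X=\sum_Q\bar y_Q(s)\prod_{c'\in\mathrm{In}(Q)\setminus\{a,c\}}\xi_{c'}.$$
Evaluate $X$ at any stopping time in the interval, and expand $X^k$ as a sum over $Q_1,\dots,Q_k$. Bound each repeated occurrence of a factor $\xi_{c'}$ by $3/\bar\ell_{c'}$. By Lemma 8, the product of the first occurrences has expectation at most $C_k$.

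Now sum over $Q_k,Q_{k-1},\dots,Q_1$ in turn. Each time apply Lemma 6(2) or (3), with $I$ consisting of $a$, $c$ and the inputs of the earlier moves. Since $q=O(\delta^3p_*)$, we get
$$\mathbb EX^k\le\big(C_k\theta^{-g}\delta^3\,\bar\ell_a\mu_cp_*\big)^k,$$
with $p_*$ replaced by $\theta$ if $c$ is a block without ports.

Stop at the first failure of (G3) in the interval. By Markov's inequality, summed over the $O(1)$ relevant shapes, a failure has probability at most $(C_k\theta^{-g}\delta)^k$. There are $O(\log^2(1/q))$ intervals, $\theta^{-1}=O(\log(1/q))$, and $k$ is arbitrary. So the total probability is negligible. ∎

## 7. Proofs of the main results

### Proof of Theorem 2

For a move or placement $Q$, let $n_Q$ count its firings so far. By the update rules, $n_Q+y_Q$ is a martingale starting at $\bar y_Q$, except that freezing or the end of a stage may delete $Q$. In particular, $\mathbb En_Q\le\bar y_Q$. Also $y_Q\le q^{-C}$ throughout, so negligible events contribute negligibly to its expectation.

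Let $Q$ be a move of level $t$. Stop its martingale when one of its inputs is frozen or stage $t$ ends, before any resulting deletion. Consider $\mathbb Ey_Q$ at that time. Spoiled inputs contribute a negligible amount, by Lemma 9. Expired inputs and the end of the stage each contribute at most $C\bar y_Qp_*/p_t$, by Lemma 8. Hence
$$\mathbb P(Q\text{ fires with all inputs live})\ge(1-Cp_*/p_t)\,\bar y_Q.$$

Apply the same argument to the placement of a block $b$ of level $t$, stopping also if $b$ is frozen. Its weight at the end of stage $0$ is negligible. So $b$ becomes present with probability at least $(p_t+\theta+d_bp_*)\mu_b$, up to a negligible error. Moves consume it with probability at most $p_t\mu_b$. It therefore enters $M$ with probability at least $(\theta+d_bp_*)\mu_b$, again up to a negligible error.

Fix an ordered edge $\vec e$. The moves of a given level $t$ and type that send a given new edge to $\vec e$ have total weight $(1-O(q))p_t\mu(\vec e)$. The orderings of $e$ have total mass $rx_e$, and the different ways for $e$ to enter $M$ are mutually exclusive. Thus
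$$\mathbb P(e\in M)\ge rx_e\Big(\sum_{(t,i,f)}(\theta+d_bp_*)+h(g+1)\sum_tp_t-CTp_*\Big).$$
Using (2) and $rh\sum_tp_t=h^2(p_1-p_*)$, the right side is at least $(1-CTp_*)x_e$. Finally, $Tp_*\le q^{1-4/m}\le q^{1-\gamma}$. ∎

### Proof of Theorem 1

We may assume $B$ is large. Take $q=1/B$ and $x_e=1/((1+\varepsilon)D)$. Then Theorem 2 applies and $x(v)\ge1-2q$. So the expected leftover is $O(nq^{1-\gamma})$, which proves the first assertion.

For the second, add the constant function to the family; this is allowed since $n\ge B$. Scale each $\omega$ so that $\max\omega=1$, which gives $\Omega:=\omega(V(H))\ge B$. Perform the reduction of Section 2 and extend $\omega$ by zero outside the first copy. By (1) and Markov's inequality, the sum of $x_e\omega(e)$ over padding edges is $O(q\Omega)$ w.o.p. By a union bound, it suffices to show that the vertices left uncovered or covered by padding edges have $\omega$-weight at most $q^{1-\gamma}\Omega$ w.o.p.

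We first bound weighted counts of firings. For fixed coefficients $a_Q\in[0,C]$ on the reactions of one stage, w.o.p.
$$\sum_Qa_Qn_Q\le\delta^{-2}\Big(1+\sum_Qa_Q\bar y_Q\Big).\tag{11}$$
If we count only moves of level $t$ having an expired input, the sum on the right may be multiplied by $p_*/p_t$.

For placements, (11) follows from $y_Q\le C\bar y_Q$ and Freedman's inequality. For moves, fix a shape and expand the $k$th moment of $\sum_Qa_Qw_Q$ as in Lemma 9. Moves sharing no input with earlier ones contribute a factor of at most $\sum_Qa_Q\bar y_Q$. The others contribute at most $C_k\theta^{-g}$, by Lemma 6(1). In the expired version, also fix the position of the expired input; Lemma 8 then gives an extra factor $p_*/p_t$ for each move of the first kind. So w.o.p. the drift of the count never exceeds $C\delta$ times the claimed bound, and Freedman's inequality gives (11).

Now follow a vertex $v$ from one present token to the next. If it does not end in a non-padding edge of $M$, then one of the following occurs.

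1. *Some reaction consuming a token whose footprint contains $v$ involves a spoiled token.* This has negligible probability. So w.o.p. such vertices have weight at most $q\Omega$.
2. *It is covered by a padding edge.* Apply (11), with $a_Q$ the $\omega$-weight of the padding edges that $Q$ places or adds. Here $\sum_Qa_Q\bar y_Q=O(q\Omega)$.
3. *It lies in the image of a fired move that has level $T$ or has an expired input.* Apply the corresponding version of (11), with $a_Q$ the $\omega$-weight of the image. At level $t$ we have $\sum_Qa_Q\bar y_Q=O(p_t\Omega)$.
4. *It is the location of a present hole $c$ that is frozen at the end of a stage.* Then $1=\ell_c\le CY_c\le Cp_*\mu_c\xi_c$. Group the holes by level, type and exit, with the vertices as one group. By Lemma 8, the weight of such holes in one group has $k$th moment at most $C_k(1+p_*\Omega)^k$.

Altogether the weight is w.o.p. at most $CT\delta^{-2}p_*\Omega\le q^{1-6/m}\Omega\le q^{1-\gamma}\Omega$. ∎

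### Proof of Corollary 3

Let $C\ge1$ be the constant of Theorem 2 for $\gamma/2$, and put $a=\lceil CDB^{-1+\gamma/2}\rceil$. We may assume $D\ge2a$, since otherwise greedy colouring suffices.

Suppose $H'\subseteq H$ has maximum degree at most $d$, where $2a\le d\le D$. Apply Theorem 2 with $x_e=1/d$ and $q=D/(Bd)$. It gives edge probabilities at least $(1-a/d)/d\ge1/(d+2a)$. Deleting edges at random, we obtain:

$(*)$ If $N\ge4a$ and $H'\subseteq H$ has maximum degree at most $N-2a$, then $H'$ has a random matching containing each edge with probability exactly $1/N$.

Let $b=\lceil C'(a+\log n)\rceil$ for a large constant $C'$. Suppose the uncoloured edges have maximum degree $d\ge4b$, and put $N=d+b$. Remove $\lfloor N/2\rfloor$ matchings in turn, using $(*)$ with $N,N-1,\dots$, and give each a new colour.

At each vertex, the outcomes "covered" and "missed" behave as draws without replacement from $N$ balls, at least $b$ of which say "missed". The hypothesis of $(*)$ holds as long as every vertex has $2a$ such balls left. By the hypergeometric Chernoff bound and a union bound over vertices, this holds throughout with positive probability.

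After this phase the maximum degree is at most $\lceil N/2\rceil\le3d/4$. The number of colours used plus the maximum degree has increased by at most $b$. After $O(\log B)$ phases the maximum degree is below $4b$, and $4rb$ further colours finish greedily. So $\chi'(H)\le D+O(b\log B)$, as required. ∎
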